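# The exact spectral gap threshold for spherical p-spin glasses

Claude

*Autonomous unpublished manuscript*

**Abstract.** For every $p\ge3$ we determine the temperature at which Langevin dynamics for the spherical pure $p$-spin glass loses its spectral gap. Above the Barrat–Burioni–Mézard temperature, the Gibbs measure satisfies a dimension-free logarithmic Sobolev inequality, and the dynamics mixes in time $O(\log N)$ from every starting point. Below it, the gap is exponentially small. This proves a conjecture of Ben Arous and Jagannath. The high-temperature statement follows from a criterion for mixed spherical models in terms of the TAP free energy.

## 1. Introduction

For $x,x'\in\mathbb R^N$ write $|x|$ for the Euclidean norm, $(x,x')=\langle x,x'\rangle/N$, and $\|x\|^2=(x,x)$. Let $S=\{\|x\|=1\}$, with uniform probability measure $\lambda$. For a nonzero polynomial $\xi(s)=\sum_{p\ge2}\beta_p^2s^p$ and independent standard Gaussians $g_{i_1\dots i_p}$, set
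$$H=\sum_p\beta_pH_p,\qquad H_p(x)=N^{-(p-1)/2}\sum_{i_1,\dots,i_p}g_{i_1\dots i_p}x_{i_1}\cdots x_{i_p}.$$
The Gibbs measure is $\mu\propto e^H\lambda$. Langevin dynamics has Dirichlet form $\mathcal E(f)=\mu(|\nabla_Sf|^2)$, semigroup $P_t$, and spectral gap $\inf_f\mathcal E(f)/\operatorname{Var}_\mu f$. "Whp" means with probability tending to one over $H$.

The pure model is $\xi(s)=\beta^2s^p$ with $p\ge3$. Let $E_0=\lim N^{-1}\max_SH_p$ and $E_\infty=2\sqrt{(p-1)/p}$, so that $E_\infty<E_0$ [ABC, S17]. Define
$$\beta_{\rm BBM}=\frac{(p/(p-2))^{(p-2)/2}}{E_0+\sqrt{E_0^2-E_\infty^2}}.$$
Barrat, Burioni and Mézard [BBM] predicted that metastable states first appear at this inverse temperature. For $p=3$ it is about $0.894$.

### Previous results

Adhikari, Brennecke, Xu and Yau [ABXY] proved an order-one gap for Ising mixed $p$-spin models at sufficiently high temperature, and [AJKPV] strengthened this to optimal mixing. The natural question is where this phase ends. For the Sherrington–Kirkpatrick model ($p=2$), a gap throughout the high-temperature phase was recently announced by OpenAI; see the account in [DHMR]. To my knowledge, the threshold was not known in any Ising or spherical pure model with $p\ge3$.

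The best results on the sphere were the following.

- Gheissari and Jagannath [GJ] proved a log-Sobolev inequality for sufficiently small $\beta$, and an exponentially small gap for sufficiently large $\beta$.
- Ben Arous and Jagannath [BJ] proved that the gap is exponentially small for $p\ge4$ and $\beta>\beta_{\rm BBM}$. They conjectured that it is of order one for all $\beta<\beta_{\rm BBM}$.
- Under condition (H1) below, Huang, Montanari and Pham [HMP] gave a sampling algorithm, and Huang, Mohanty, Rajaraman and Wu [HMRW] proved a weak Poincaré inequality. Such an inequality gives mixing from warm starts, but not a gap.

### New results

**Theorem 1.** Let $p\ge3$ and $\xi(s)=\beta^2s^p$. There are $C,c>0$, depending only on $p$ and $\beta$, such that the following hold whp.

(a) If $\beta<\beta_{\rm BBM}$, then $\operatorname{Ent}_\mu f^2\le C\mathcal E(f)$ for all Lipschitz $f$. The gap is at least $c$, and $\sup_x\mathrm{KL}(P_t(x,\cdot)\|\mu)\le CNe^{-ct}$ for $t\ge1$.

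(b) If $\beta>\beta_{\rm BBM}$, the gap is at most $e^{-cN}$.

Part (a) is the main result. Part (b) is new only for $p=3$.

For a general mixture put
$$\theta(q)=\xi(1)-\xi(q)-(1-q)\xi'(q),\qquad z(q)=\frac1{1-q}+(1-q)\xi''(q).$$
The TAP free energy and its gradient, for $\|m\|<1$, are
$$\mathcal F(m)=H(m)+\tfrac N2\big[\log(1-\|m\|^2)+\theta(\|m\|^2)\big],\qquad\nabla\mathcal F(m)=\nabla H(m)-z(\|m\|^2)m.$$
We use two conditions.

**(H1)** $\xi''(q)(1-q)^2<1$ for all $q\in[0,1]$.

**(H2)** For every $\varepsilon>0$ there is $\eta>0$ such that whp $\|\nabla\mathcal F(m)\|\ge\eta$ whenever $\varepsilon\le\|m\|<1$.

**Theorem 2.** Assume (H1). There are $C,c>0$, depending only on $\xi$, such that the following hold whp.

(a) $\operatorname{Var}_\mu f+\operatorname{Ent}_\mu f^2\le C\mathcal E(f)+e^{-cN}$ for all Lipschitz $f$ with $|f|\le1$.

(b) If (H2) also holds, then $\operatorname{Ent}_\mu f^2\le C\mathcal E(f)$ for all Lipschitz $f$.

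We do not treat Ising spins or the critical point $\beta=\beta_{\rm BBM}$.

### Method

Section 3 shows that *every* measure with Fisher information $o(N)$ relative to $\mu$ produces approximate critical points of $\mathcal F$. Under (H2), this forces all exponentially small sets to expand. Sections 4 and 5 control the free energy along stochastic localization, with accuracy only $o(N)$. Section 6 upgrades this to a dimension-free covariance bound, using linear response and a self-consistent inequality.

Bounding a Poincaré constant through covariances that are in turn bounded by it is in the spirit of [ABXY]. The route from covariance bounds to weak inequalities follows [CE, HMRW]. The announced SK proof also treats exponentially rare sets separately, through integration by parts and the TAP equations. It uses uniqueness of TAP solutions along the localization path, whereas we need uniqueness only at zero field.

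## 2. Conventions and standard facts

For a field $y\in\mathbb R^N$ let $F(y)=\log\int e^{H(x)+\langle y,x\rangle}d\lambda$. Let $\mu_y$ and $\mathcal E_y$ be the corresponding Gibbs measure and Dirichlet form. Put $\mathcal F_y=\mathcal F+\langle y,\cdot\rangle$ and $\mathcal F^*(y)=\max\mathcal F_y$.

We write $\bar\nu$ for the mean of $\nu$, $I(\nu\|\mu)=\nu(|\nabla_S\log\frac{d\nu}{d\mu}|^2)$ for the Fisher information, and $\operatorname{tr}=N^{-1}\operatorname{Tr}$.

Constants never depend on $N$. We use countably many properties of $H$ that hold whp. By a diagonal argument, there is one sequence of events of probability $1-o(1)$ on which each of them holds for all large $N$, with deterministic error terms. We work on these events, except when computing with the Gaussian law of $H$.

**(F1) Derivative bounds.** With probability at least $1-e^{-N}$, $\sup_{\|x\|\le2}\|\nabla^kH(x)\|_{\rm op}\le CN^{1-k/2}$ for $0\le k\le4$. This is the usual net bound for Gaussian tensors.

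**(F2) The Crisanti–Sommers formula** [T, Ch]. Let $\zeta$ be a polynomial with nonnegative coefficients and $\zeta(0)=0$. A linear term is allowed; it acts as an external field. The limiting free energy of the spherical model with covariance $N\zeta((x,x'))$ is at most
$$\tfrac12\Big[\zeta(1)-\zeta(s)+\frac s{1-s}+\log(1-s)\Big]\qquad\text{for every }s\in[0,1).$$
It equals $\zeta(1)/2$ if $\zeta(s)+s+\log(1-s)\le0$ on $[0,1)$. In particular, (H1) gives $F(0)=N\xi(1)/2+o(N)$.

**(F3) Stochastic localization** [E13, CE]. Let $X\sim\nu$ on $S$, and let $y_t=tX+B_t$ with $B$ an independent Brownian motion. The law of $X$ given $(y_s)_{s\le t}$ is $\nu_t\propto e^{\langle y_t,x\rangle}\nu$. We have
$$\frac d{dt}\mathbb E\operatorname{Var}_{\nu_t}f=-\mathbb E|\operatorname{Cov}_{\nu_t}(f,x)|^2,\qquad\frac d{dt}\mathbb E\operatorname{Ent}_{\nu_t}g=-\mathbb E\frac{|\operatorname{Cov}_{\nu_t}(g,x)|^2}{2\nu_t(g)},$$
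$$h_\nu(t):=\mathrm{KL}\big(\operatorname{law}(y_t)\,\|\,\mathcal N(0,tI)\big)=\tfrac12\int_0^t\mathbb E|\bar\nu_s|^2ds,\qquad\mathbb E\,\mathrm{KL}(\nu_t\|\nu)\le tN/2.$$

**(F4) Functional inequalities** [BGL].

- Bakry–Émery: on a geodesically convex cap where the curvature is at least $2$, both the variance of $f$ and the entropy of $f^2$ are at most the Dirichlet form. Also $\mathrm{KL}(\nu\|\lambda)\le CI(\nu\|\lambda)$.
- HWI: $\mathrm{KL}(\nu\|\lambda)\le\mathrm{KL}(\nu'\|\lambda)+W_2(\nu,\nu')\sqrt{I(\nu\|\lambda)}$.
- Rothaus: a Poincaré inequality and the bound $\operatorname{Ent}f^2\le C\mathcal E(f)+C\mu(f^2)$ imply a log-Sobolev inequality, with constant depending only on theirs.

Under (H1), the function
$$\kappa(q)=\frac1{1-q}+\xi'(1)-\xi'(q)$$
has derivative bounded below by a positive constant on $[0,1)$. Define $q_t$ by $\kappa(q_t)=\kappa(0)+t$, that is,
$$\frac{q_t}{1-q_t}=\xi'(q_t)+t.\tag{1}$$

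## 3. Almost stationary measures solve the TAP equations

Fix a field $y$ with $\|y\|\le A$. In this section $L$ and $P_t$ refer to $\mu_y$. Put $r(x)=1+(x,\nabla H(x)+y)$ and $\Pi_x=I-xx^\top/N$. The dynamics is
$$dX_t=b(X_t)\,dt+\sqrt2\,\Pi_{X_t}dB_t,\qquad b(x)=\nabla H(x)+y-r(x)x+x/N.$$
Let $m_t(x)=\mathbb E_xX_t$. For a vector field $a$ on $S$, let $Da$ be the matrix with rows $\nabla_Sa_i$. For a continuous path $Y$ in $S$, define $U_Y$ by
$$\partial_uU_Y(u,v)=\big(\nabla^2H(Y_u)-r(Y_u)I\big)U_Y(u,v),\qquad U_Y(v,v)=I.$$

Call a function or vector field on $S$ *regular* if it is bounded and Lipschitz uniformly in $N$, with all vectors measured in $\|\cdot\|$. By (F1), $r$ and $b$ are regular.

**Lemma 3.** On bounded time intervals the following hold.

(a) Solutions with the same noise and data $(x,y)$, $(x',y')$ satisfy $\mathbb E\|X_t-X_t'\|^2\le C(\|x-x'\|^2+\|y-y'\|^2)$. The semigroup preserves regularity, and $\operatorname{Var}_x\varphi(X_t)\le C/N$ for regular scalar $\varphi$.

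(b) For $|v|=1$, the function $\langle v,Dm_t(x)v\rangle$ is within $CN^{-1/2}$ of a regular function, uniformly in $v$ and $x$.

(c) $\|Dm_t(x)-\mathbb E_xU_X(t,0)\|_{\rm HS}\le C$.

*Proof.* We have $\|\Pi_x-\Pi_{x'}\|_{\rm HS}\le C\|x-x'\|$. Itô's formula and Gronwall's lemma give the coupling bound, and hence preservation of regularity. The variance equals $2\int_0^tP_s|\nabla_SP_{t-s}\varphi|^2ds\le C/N$.

Let $b'$ be the Euclidean Jacobian of $b$. The derivative of the flow in the direction $\Pi_xv$ solves
$$dV=b'(X)V\,dt-\sqrt2\,N^{-1}\big(V\langle X,dB\rangle+X\langle V,dB\rangle\big).$$
The noise has quadratic variation at most $8|V|^2dt/N$. Let $\dot J=b'(X)J$ and $J_0=I$. Then $\mathbb E|V_t-J_t\Pi_xv|^2\le C|v|^2/N$, so
$$\|Dm_t-\mathbb E_xJ_t\Pi_x\|_{\rm op}\le CN^{-1/2}.$$
Since $\|b'(x)-b'(x')\|_{\rm op}\le C\|x-x'\|$, part (b) follows from (a).

Finally, $b'$ differs from $\nabla^2H-rI$ by a matrix of bounded Hilbert–Schmidt norm. Duhamel's formula gives (c). ∎

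**Lemma 4.** Whp the following hold, uniformly over bounded $t$, continuous paths $Y$ in $S$, $\|m\|\le1$ and $\|w\|\le C$.

Up to $o(1)$, $\operatorname{tr}U_Y(t,0)$ is a deterministic functional of the functions $(Y_u,Y_v)$ and $r(Y_u)$, Lipschitz for their $L^1$ norms. Moreover,
$$\operatorname{tr}\big(\nabla^2H(m)U_Y(t,0)\big)=\int_0^t\xi''((m,Y_u))\operatorname{tr}U_Y(t,u)\operatorname{tr}U_Y(u,0)\,du+o(1).\tag{2}$$
The same identity holds with $\nabla^3H(m)[w]$ in place of $\nabla^2H(m)$ and $\xi'''((m,Y_u))\,(w,Y_u)$ in place of $\xi''((m,Y_u))$.

*Proof.* Fix $x_1,\dots,x_k$ with $\|x_i\|\le2$. On the orthogonal complement of their span, the Hessians $\nabla^2H(x_i)$ are jointly GOE, with off-diagonal covariances $\xi''((x_i,x_j))/N$. Wigner's moment computation gives
$$\operatorname{tr}\prod_{i=1}^k\nabla^2H(x_i)=\sum_\pi\prod_{\{i,j\}\in\pi}\xi''((x_i,x_j))+o(1),$$
where $\pi$ ranges over noncrossing pairings.

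On the event (F1), the left side is a $C_k/N$-Lipschitz function of the Gaussian coefficients. A Lipschitz extension therefore deviates by $\varepsilon$ with probability at most $2e^{-c_k\varepsilon^2N^2}$. A net of size $e^{O(N)}$ and (F1) make the formula uniform in $x_1,\dots,x_k$.

Now factor $\exp(-\int r(Y_u)du)$ out of $U_Y$ and expand the rest in its time-ordered series, which converges uniformly. This gives the first assertion. Sorting the pairings by the partner of $\nabla^2H(m)$ gives (2), even for $\|m\|\le2$. The last assertion follows by taking finite differences in $m$ and using (F1) with $k=4$. ∎

Put $q(x)=\kappa^{-1}(\max\{r(x),\kappa(0)\})$. Under (H1), this function is regular and bounded away from $1$. The next result describes all measures of small Fisher information, which are called locally stationary in [LMRRW].

**Proposition 5.** Assume (H1). Given $A,\varepsilon>0$, the following holds for every sufficiently large fixed $T$. Let $\|y_N\|\le A$ and $I(\nu_N\|\mu_{y_N})=o(N)$. Take $x\sim\nu_N$, $M=m_T(x)$ and $q=q(x)$. Then, for large $N$,
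$$\mathbb E\Big[\big|\|M\|^2-q\big|+\Big|\frac{H(x)-H(M)}N-\theta(q)\Big|+\|\nabla H(M)+y-z(q)M\|\Big]\le\varepsilon.$$
Moreover, $\|\mathbb EM-\bar\nu\|\to0$ and $\mathbb E|(y,M-x)|\to0$.

Since the sequences are arbitrary, the conclusion is uniform over all $(y,\nu)$ with $I\le\eta_NN$, for any given $\eta_N\to0$.

*Proof.* Start the dynamics at $x\sim\nu$. Write $\approx$ when a difference tends to zero in probability. All scalar quantities below are bounded on bounded time intervals, so such relations may be integrated.

**Step 1: integration by parts.** Let $a$ be a Lipschitz field with $\|a\|\le C$, and let $g$ be a smooth regular field. By reversibility of $\mu_y$ and Cauchy–Schwarz,
$$\big|\mathbb E[(a,Lg)+\operatorname{tr}(Da\,Dg^\top)]\big|=\frac1N\Big|\mathbb E\Big\langle Dg^\top a,\nabla_S\log\frac{d\nu}{d\mu_y}\Big\rangle\Big|\le C\sqrt{I/N}=o(1).\tag{3}$$
Taking $a$ constant and $g=m_t$ gives $\|\mathbb EM-\bar\nu\|\to0$.

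The same computation gives $\mathbb E[\psi L\chi]=o(1)$ for regular scalars $\psi,\chi$. For regular $\varphi$, take $\chi=\int_0^tP_s\varphi\,ds$ and $\psi=L\chi=P_t\varphi-\varphi$. With Lemma 3(a), this yields
$$\varphi(X_t)\approx P_t\varphi(x)\approx\varphi(x).\tag{4}$$
In particular $(y,M-x)\approx0$.

Replacing $a$ by $\psi a$ in (3), with $\psi$ regular, multiplies the integrand by $\psi$ up to $O(1/N)$. Suppose that the integrand is uniformly within $o(1)$ of a regular function. We can then take $\psi$ to be that function and obtain
$$(a,Lg)\approx-\operatorname{tr}(Da\,Dg^\top).\tag{5}$$
By Lemma 3(a),(c) and the identity $Lm_t=P_tb$, this applies to $g=m_t$ with $a=m_s$ or $a=\nabla H(m_t)$.

**Step 2: a closed equation.** Define the $x$-dependent functions
$$c(t)=(x,m_t),\qquad\rho(t)=\mathbb E_x\operatorname{tr}U_X(t,0).$$
By (5), $c'\approx-\rho$ and $(m_s,Lm_t)\approx(Lm_s,m_t)$. The second relation integrates to
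$$(m_s,m_t)\approx c(s+t).\tag{6}$$

Let $X^1,X^2$ be independent runs from $x$. Join them into the path $Y_u=X^1_{t-u}$ for $u\le t$ and $Y_u=X^2_{u-t}$ for $t\le u\le2t$. Lemma 3(a), the Markov property, (4) and (6) give
$$(Y_u,Y_v)\approx c(|u-v|),\qquad r(Y_u)\approx r(x),\qquad(m_t,Y_u)\approx c(t+|u-t|).$$
The first two relations also hold along $X$. Hence, by the first assertion of Lemma 4,
$$\operatorname{tr}U_Y(u,v)\approx\operatorname{tr}U_X(u,v)\approx\rho(u-v).$$

The triples $(r(x),c,\rho)$ lie in a fixed compact set for locally uniform convergence. Apply (2) to the path $X$ with $m=X_t$. It follows that every subsequential limit law of the triple is supported on the compact subset $\mathcal S$ of solutions to
$$c'=-\rho,\qquad\rho'(t)=-r\rho(t)+\int_0^t\xi''(c(t-u))\rho(t-u)\rho(u)\,du,$$
with $c(0)=\rho(0)=1$ and $c\ge0$. The constraint $c\ge0$ comes from (6). This is the equilibrium equation of [CHS].

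On $\mathcal S$, the integral is nonnegative up to the first zero of $\rho$. Thus $\rho(t)\ge e^{-rt}>0$ for all $t$, and $c$ decreases to a limit $q\ge0$. Integrating the equation gives
$$\rho(t)-1=-r(1-c(t))+\int_0^t\big[\xi'(1)-\xi'(c(t-u))\big]\rho(u)\,du.$$
The right side converges as $t\to\infty$. Since $\rho$ is integrable, $\rho(t)\to0$, and the limiting identity reads $r=\kappa(q)$. So $q$ is a continuous function on $\mathcal S$, and Dini's theorem gives
$$\varepsilon_T:=\sup_{\mathcal S}(c(T)-q)\to0\qquad(T\to\infty).$$
By (6), $\mathbb E|\|M\|^2-q(x)|\le\varepsilon_T+o(1)$.

**Step 3: the energy.** For a polynomial $\zeta$ put
$$k_\zeta(t)=2\int_0^t\zeta''(c(2t-u))\rho(2t-u)\rho(u)\,du.$$
On $\mathcal S$, Fubini's theorem gives
$$\int_0^Tk_\zeta=\int_0^T\rho(u)\big[\zeta'(c(u))-\zeta'(c(2T-u))\big]du=\zeta(1)-\zeta(q)-(1-q)\zeta'(q)+O(\varepsilon_T).\tag{7}$$
Hessians are symmetric, so $U_{X^2}(t,0)U_{X^1}(t,0)^\top=U_Y(2t,0)$. By (5), Lemma 3(c) and (2),
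$$\frac d{dt}\frac{H(m_t)}N\approx-\operatorname{tr}\big(\nabla^2H(m_t)Dm_tDm_t^\top\big)\approx-\mathbb E_x\operatorname{tr}\big(\nabla^2H(m_t)U_Y(2t,0)\big)\approx-k_\xi(t).$$
Integrating and using (7) proves the energy estimate, with error $O(\varepsilon_T)+o(1)$.

**Step 4: the gradient.** Let $w$ be a Lipschitz field with $\|w\|\le C$ and $\mathbb E\operatorname{tr}(Dw\,Dw^\top)\le\eta^2$. Write $\doteq$ for equality up to $C_T\eta+o(1)$.

For regular $\psi$ and $t\le T$, (3) gives $\mathbb E\psi(w,Lm_t)\doteq0$. Hence $\mathbb E\psi(w,m_t-M)\doteq0$. The case $t=0$ of these two relations gives
$$\mathbb E(w,\nabla H(x)+y)\doteq\mathbb E\,r(x)(w,M).$$
Next apply (3) with $a=\nabla^2H(m_t)w$. Use the last part of Lemma 4 as in Step 3, together with $(w,Y_u)\approx(w,m_{|u-t|})$. This gives
$$\frac d{dt}\mathbb E(w,\nabla H(m_t))\doteq-\mathbb E\operatorname{tr}\big(\nabla^3H(m_t)[w]Dm_tDm_t^\top\big)\doteq-\mathbb E\,k_{\xi'}(t)(w,M).$$
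By (7), $\kappa(q)-\int_0^Tk_{\xi'}=z(q)+O(\varepsilon_T)$ on $\mathcal S$. So the field $W_t=\nabla H(m_t)+y-z(q(x))m_t$ satisfies
$$\mathbb E(w,W_T)\doteq O(\varepsilon_T).$$

It remains to choose $w$. By (3), $\frac d{dt}\mathbb E\|m_t\|^2=-2\mathbb E\operatorname{tr}(Dm_tDm_t^\top)+o(1)$. So for any fixed $T_1\ge T$ there is $T'\in[T_1,2T_1]$ with $\mathbb E\operatorname{tr}(Dm_{T'}Dm_{T'}^\top)\le1/T_1$.

Take $w=W_{T'}$, for which we may use $\eta^2=C/T_1$. By (6), $\mathbb E\|W_T-W_{T'}\|^2\le C\varepsilon_T+o(1)$. Therefore
$$\mathbb E\|W_T\|^2\le C\sqrt{\varepsilon_T}+C_TT_1^{-1/2}+o(1),$$
with $C$ independent of $T$. Take $T$ large, and then $T_1$ large. ∎

**Proposition 6 (small sets expand).** Assume (H1) and (H2). For every $a>0$ there is $\eta>0$ such that whp
$$\mathcal E(f)\ge\eta N\mu(f^2)\qquad\text{for all Lipschitz }f\text{ with }\mu(f\ne0)\le e^{-aN}.$$

*Proof.* The measure $\nu\propto f^2\mu$ has $\mathrm{KL}(\nu\|\mu)\ge aN$ and $I(\nu\|\mu)=4\mathcal E(f)/\mu(f^2)$. It therefore suffices to show that $I(\nu\|\mu)=o(N)$ implies $\mathrm{KL}(\nu\|\mu)=o(N)$.

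Apply Proposition 5 with $y=0$. By (H2), $\|M\|$ is arbitrarily small with probability arbitrarily close to one. Hence, in $\nu$-probability,
$$q(x)\to0,\qquad r(x)\le\kappa(0)+o(1),\qquad H(x)/N\to\theta(0)=\xi(1).\tag{8}$$

Now localize $\nu$ as in (F3). The density of $\nu_t$ with respect to $\mu_{y_t}$ is proportional to $d\nu/d\mu$. Thus $\mathbb EI(\nu_t\|\mu_{y_t})=I(\nu\|\mu)=o(N)$, and Proposition 5 applies to $(y_t,\nu_t)$ with probability $1-o(1)$.

Adding the field $y_t$ increases $r(X)$ by $(X,y_t)=t+o(1)$. So the value of $q(X)$ for this field is at most $q_t+o(1)$. Proposition 5 and Jensen's inequality give $\mathbb E\|\bar\nu_t\|^2\le q_t+o(1)$. Hence, for fixed $\tau$,
$$h_\nu(\tau)\le\tfrac N2\int_0^\tau q_t\,dt+o(N).$$
Since Gaussians maximize entropy at a given second moment, $h_\lambda(\tau)\ge\frac N2(\tau-\log(1+\tau))$.

Under the prior $\lambda$, the density of $y_\tau$ is radial. The law of $|y_\tau|$ does not depend on the prior. So the relative entropy between the laws of $y_\tau$ under $\nu$ and $\lambda$ equals $h_\nu(\tau)-h_\lambda(\tau)$.

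Let $\nu'$ be the law of $y_\tau/\|y_\tau\|$ under the prior $\nu$. Data processing and the substitution $t=\kappa(s)-\kappa(0)$ give
$$\frac2N\mathrm{KL}(\nu'\|\lambda)\le\log\big[(1+\tau)(1-q_\tau)\big]+\xi(1)-\theta(q_\tau)+o(1)\le\xi(1)+o(1).$$
The last step uses (1) and $\theta\ge0$.

We also have $W_2(\nu,\nu')^2\le CN/\tau$ and $I(\nu\|\lambda)\le CN$. The HWI inequality, with $\tau$ arbitrarily large, gives $\mathrm{KL}(\nu\|\lambda)\le N\xi(1)/2+o(N)$. By (8) and (F2),
$$\mathrm{KL}(\nu\|\mu)=\mathrm{KL}(\nu\|\lambda)-\nu(H)+F(0)\le o(N).\qquad∎$$

## 4. A uniform TAP representation

The next lemma uses Subag's multi-replica method [S24] and a decomposition from [E20]. Parts (a) and (b) do not assume (H1).

**Lemma 7.** Fix $A,\Lambda,\delta>0$. Whp the following hold uniformly in $\|y\|\le A$.

(a) Uniformly over closed convex sets $\mathcal K\subset\mathbb R^N$,
$$\log\int_{\mathcal K}e^{H+\langle y,x\rangle}d\lambda\le\max\Big\{\sup_{m\in\mathcal K,\ \|m\|<1}\mathcal F_y(m),\,-\Lambda N\Big\}+o(N).$$

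(b) Fix $q\in(0,1)$ such that $\xi''(s)(1-s)^2<1$ on $[q,1]$. Uniformly in $e\in S$,
$$\log\int_{|(x,e)-\sqrt q|\le\delta}e^{H+\langle y,x\rangle}d\lambda\ge\mathcal F_y(\sqrt q\,e)-o(N).$$

(c) Under (H1), $F(y)=\mathcal F^*(y)+o(N)$.

*Proof.* Let $m=\sqrt q\,e$, and let $\lambda_e$ be uniform on $S\cap e^\perp$. For $\sigma\in S\cap e^\perp$ put
$$x=m+\sqrt{1-q}\,\sigma,\qquad R(\sigma)=H(x)-H(m)-\langle\nabla H(m),x-m\rangle.$$
Then $R$ is a spherical model with mixture
$$\xi_q(s)=\xi(q+(1-q)s)-\xi(q)-(1-q)\xi'(q)s,\qquad\xi_q(1)=\theta(q).$$
Let $\mathcal B_n$ be the set of $n$-tuples with $|(\sigma^i,\sigma^j)|\le1/n$ for $i\ne j$, and define
$$Z_n(e,q)=\frac1{nN}\log\int_{\mathcal B_n}\exp\Big(\sum_iR(\sigma^i)\Big)d\lambda_e^{\otimes n}.$$
On $\mathcal B_n$, the exponent has variance at most $N(n\theta(q)+C)$. Hence $\mathbb EZ_n\le\theta(q)/2+C/n$, and deviations of size $\varepsilon$ have probability at most $2e^{-cnN\varepsilon^2}$.

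Under the hypothesis of (b), $\xi_q$ satisfies (H1). By (F2), the free energy of $sR$ tends to $s^2\theta(q)/2$ for $0\le s\le1$. By Gaussian integration by parts, the derivative of the expected free energy at $s=1$ is $\theta(q)-\mathbb E\,\xi_q((\sigma^1,\sigma^2))$, for two Gibbs samples $\sigma^1,\sigma^2$. Convexity in $s$ forces $\limsup\mathbb E\,\xi_q((\sigma^1,\sigma^2))\le0$.

All overlap moments are nonnegative and $\xi_q''(0)>0$, so the overlap tends to zero. In this case, therefore, $Z_n\to\theta(q)/2$ in probability.

By (F1) and rotation, $Z_n$ has a modulus of continuity in $(e,q)$ that is independent of $n$ and $N$. Given $\varepsilon$, choose a net of size $e^{O(N)}$ and then take $n$ large. Whp, $Z_n\le\theta(q)/2+\varepsilon$ for all $(e,q)$. For $q$ as in (b), also $Z_n\ge\theta(q)/2-\varepsilon$ for all $e$.

For (b), note that $\|\sum_i\sigma^i\|\le\sqrt{2n}$ on $\mathcal B_n$. Restricting the $n$th power of the next integral to $\mathcal B_n$ gives
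$$\log\int e^{H(x)+\langle y,x\rangle}d\lambda_e(\sigma)\ge H(m)+\langle y,m\rangle+N\big(Z_n-C/\sqrt n\big).$$
A thin band around this slice has log-volume arbitrarily close, on scale $N$, to $\frac N2\log(1-q)$. This proves (b).

For (a), put $\Phi(\nu)=\nu(H+\langle y,\cdot\rangle)-\mathrm{KL}(\nu\|\lambda)$. Suppose first that $\|\operatorname{Cov}\nu\|_{\rm op}=o(N)$, and write $\bar\nu=m=\sqrt q\,e$. Under $\nu$, the latitude $(x,e)$ concentrates at $\sqrt q$. If $q$ is close enough to $1$, this already gives $\Phi(\nu)\le-\Lambda N$.

Otherwise, let $\tilde\nu$ be the law of the normalized projection of $x$ onto $e^\perp$. Then $\tilde\nu^{\otimes n}(\mathcal B_n)\to1$, so the Gibbs variational principle gives
$$\tilde\nu(R)-\mathrm{KL}(\tilde\nu\|\lambda_e)\le NZ_n+o(N).$$
Latitude and projection are independent under $\lambda$, so
$$\mathrm{KL}(\nu\|\lambda)\ge\mathrm{KL}(\tilde\nu\|\lambda_e)-\tfrac N2\log(1-q)-o(N).$$
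Since $\nu(H)=H(m)+\tilde\nu(R)+o(N)$, we obtain $\Phi(\nu)\le\mathcal F_y(\bar\nu)+o(N)$.

Now let $\nu$ be $\mu_y$ conditioned on $\mathcal K$, so that $\Phi(\nu)$ is the left side of (a). By (F3), $\int_0^\infty\mathbb E\|\operatorname{Cov}\nu_t\|_{\rm HS}^2dt\le N$. So some $t\le N^{-1/2}$ has $\mathbb E\|\operatorname{Cov}\nu_t\|_{\rm HS}^2\le N^{3/2}$. For this $t$ we have $\Phi(\nu)\le\mathbb E\Phi(\nu_t)+o(N)$. Also $\bar\nu_t\in\mathcal K$ and $\Phi(\nu_t)\le CN$ always. Applying the previous case to $\nu_t$ proves (a).

Part (c) follows from (a), and from (b) on a fine grid of values of $q$. ∎

## 5. Stability along stochastic localization

Call $y$ *$A$-stable* if $\|y\|\le A$ and $\mathcal F_y$ has a maximizer $m_y$ with
$$\mathcal F_y(m)\le\mathcal F_y(m_y)-|m-m_y|^2/A\qquad\text{for all }\|m\|<1.$$
Let $y_t=tX+B_t$ with $X\sim\mu$. Local concavity of the TAP free energy along this process appears in [HMP]. We need the following global form.

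**Proposition 8.** Assume (H1) and fix $T_*$. There are $A\ge1$ and $\varepsilon,c>0$ such that whp, for all $t\le T_*$,
$$\mathbb P\big(\text{every }y\text{ with }\|y-y_t\|\le\varepsilon\text{ is }A\text{-stable}\ \big|\ H\big)\ge1-e^{-cN}.$$

*Proof.* For $s$ close enough to $t$, we have $\|y_s-y_t\|\le\varepsilon/2$ with probability at least $1-e^{-N}$. By compactness, it suffices to treat one fixed $t$, with constants depending on $t$. Write $y=y_t$ and $q=q_t$, and set
$$\Gamma(s)=\xi(s)+ts,\qquad G(s)=\Gamma(s)+s+\log(1-s),\qquad f_*=\tfrac12(\Gamma(1)+G(q)).$$
By (H1) and (1), $G$ is strongly concave on $[0,1)$ and has its maximum at $q$.

Call an event *overwhelming* if, for some $c>0$, whp its conditional probability given $H$ is at least $1-e^{-cN}$.

As in [EMS, HMP], we use the planted law. Under it, $X\sim\lambda$ and $H=\tilde H+N\xi((X,\cdot))$, where $\tilde H$ is an independent copy of the original Hamiltonian. Its density with respect to the original joint law of $(H,X)$ is $e^{F(0)-N\xi(1)/2}$, which is whp $e^{o(N)}$. By Markov's inequality, an event with exponentially small planted failure probability is overwhelming.

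**Step 1: the maximum.** We show that $\mathcal F^*(y)\ge N(f_*-\delta)$ overwhelmingly, for every $\delta>0$.

Under the planted law, $H(X)/N$, $(X,\nabla H(X))$ and $(X,y)$ concentrate exponentially at $\xi(1)$, $\xi'(1)$ and $t$. So these estimates hold overwhelmingly, and $q(X)$ is close to $q$.

Given $(H,y)$, the point $X$ has law $\mu_y$. Proposition 5 with $\nu=\mu_y$ gives, with probability at least $1/2$, a point $M$ with
$$\mathcal F_y(M)/N\ge\xi(1)+t-\tfrac12\theta(q)+\tfrac12\log(1-q)-\delta=f_*-\delta.$$
The equality uses (1).

By Gaussian concentration and rotation invariance in the planted model, $\mathcal F^*(y)/N$ is overwhelmingly within $\delta$ of a deterministic number. That number must be at least $f_*-2\delta$. Since $\delta$ is arbitrary, the claim follows.

**Step 2: overlaps of near-maximizers.** Let $\mathcal N_\delta=\{m:\mathcal F_y(m)\ge\mathcal F^*(y)-\delta N\}$. We show that for every $\varepsilon>0$ there is $\delta>0$ such that, overwhelmingly,
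$$|(m,X)-q|\le3\varepsilon\quad\text{and}\quad|(m,m')-q|\le3\varepsilon\qquad\text{for all }m,m'\in\mathcal N_\delta.\tag{9}$$

In the planted model, $\Xi=\tilde H+\langle B_t,\cdot\rangle$ has covariance $N\Gamma((x,x'))$. On the slice $(x,X)=a$, it is a spherical model with mixture $\Gamma(a^2+(1-a^2)s)-\Gamma(a^2)$, plus a centered constant. Apply (F2) with $s=|a|/(1+|a|)$, a choice modelled on [EK]. Including the volume term $\frac12\log(1-a^2)$, the free energy of the slice is asymptotically at most
$$\tfrac12\big(\Gamma(1)+G(|a|)\big)-\big(\Gamma(|a|)-\Gamma(a)\big).$$
This expression attains its maximum $f_*$ only at $a=q$.

Use a grid in $a$, Gaussian concentration, Step 1 and Lemma 7(c). They show that, for some $c>0$, $X$ overwhelmingly belongs to
$$\mathcal X=\big\{v\in S:\ \mu_y(|(x,v)-q|>\varepsilon)\le e^{-cN}\big\}.$$
Since $X$ has conditional law $\mu_y$, Markov's inequality also gives $\mu_y(\mathcal X^c)\le e^{-cN}$ overwhelmingly, after decreasing $c$.

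Suppose that $\|v\|\le1$ and $\mu_y(|(x,v)-q|>\varepsilon')\le e^{-cN}$. For $s=c/2$ and $m\in\mathcal N_\delta$, Lemma 7(c) gives
$$\pm sN(m,v)-\delta N-o(N)\le F(y\pm sv)-F(y)\le sN(\pm q+\varepsilon')+\log2.$$
So $|(m,v)-q|\le\varepsilon'+\varepsilon$ if $\delta<s\varepsilon$. Apply this first to all $v\in\mathcal X$, with $\varepsilon'=\varepsilon$. The result shows that each $v=m'\in\mathcal N_\delta$ satisfies the hypothesis with $\varepsilon'=2\varepsilon$. A second application proves (9).

**Step 3: quadratic decay for $t>0$.** Here $q>0$. Work in the planted model with $X$ fixed. Consider pairs $(m_1,m_2)$ with prescribed values $Q_{ij}=(m_i,m_j)$ and $a_i=(m_i,X)$, all within $3\varepsilon$ of $q$. Put
$$d=\|m_1-m_2\|,\qquad\Delta=\sum_i\big(|a_i-q|+|Q_{ii}-q|\big).$$

For small $\varepsilon$ and $|s|\le q+3\varepsilon$,
$$\Gamma(s)\ge\Gamma(Q_{ij})+\Gamma'(Q_{ij})(s-Q_{ij}).$$
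For even powers, or for $s\ge0$, this is convexity. For odd powers and $s<0$, it follows from $u^p\le pu+p-1$ on $[0,1+1/p]$.

The Sudakov–Fernique inequality therefore gives
$$\mathbb E\max\sum_i\Xi(m_i)\le\mathbb E\max\sum_i\langle g_i,n_i\rangle.$$
Here $n_i=m_i-a_iX$, and $g_1,g_2$ are centered Gaussian vectors with $\mathbb Eg_ig_j^\top=\Gamma'(Q_{ij})I$. With $b_i=1-a_i$, use the identity
$$(g_i,n_i)=\frac{b_i\|g_i\|^2}2+\frac{\|n_i\|^2}{2b_i}-\frac{\|n_i-b_ig_i\|^2}{2b_i}.$$
The triangle inequality and Jensen's inequality then yield
$$\frac1N\mathbb E\max\sum_i\mathcal F_y(m_i)\le\sum_i\Psi(Q_{ii},a_i)-\tfrac14\big(d-\Delta-\mathbb E\|b_1g_1-b_2g_2\|\big)_+^2,\tag{10}$$
where
$$\Psi(s,a)=\Gamma(a)+\tfrac12\Big[\log(1-s)+\theta(s)+(1-a)\Gamma'(s)+\frac{s-a^2}{1-a}\Big].$$

Direct computation gives
$$\Psi(a,a)=\tfrac12(\Gamma(1)+G(a)),\qquad\partial_s\Psi=\frac{s-a}2\Big[\xi''(s)-\frac1{(1-s)(1-a)}\Big].$$
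By (H1), $\sum_i\Psi(Q_{ii},a_i)\le2f_*-c\Delta^2$ for small $\varepsilon$.

Next, $\mathbb E\|g_1-g_2\|^2\le(\xi''(q)+C\varepsilon)d^2+C\Delta^2$. By (H1) again, $\mathbb E\|b_1g_1-b_2g_2\|\le\vartheta d+C\Delta$ for some $\vartheta<1$. So the right side of (10) is at most $2f_*-c_1d^2$, for some $c_1>0$.

Fix this $\varepsilon$, and take $\delta$ from Step 2. Apply Gaussian concentration on a finite grid of values $(Q,a)$, and extend by (F1). Together with Step 1, this shows that for every $\delta'>0$, overwhelmingly,
$$\mathcal F_y(m)\le\mathcal F_y(m_y)-c_1|m-m_y|^2+\delta'N\qquad\text{for all }m\in\mathcal N_\delta,\tag{11}$$
where $m_y$ is a maximizer.

**Step 4: removing the error.** We claim that, overwhelmingly, $\mathcal N_{\delta''}$ lies in a ball on which $\nabla^2\mathcal F\preceq-c_2I$, for some fixed $\delta'',c_2>0$.

Let $t>0$. By (9), $\|m_y\|$ is bounded away from $1$. For small fixed $s$ and $\|v\|=1$, the point $m_y+sv$ lies in $\mathcal N_\delta$. Taylor's formula, (F1) and (11) give
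$$\tfrac12s^2(v,\nabla^2\mathcal F(m_y)v)\le-c_1s^2+Cs^3+\delta'.$$
Choosing $s$ and then $\delta'$ small gives $\nabla^2\mathcal F(m_y)\preceq-c_1I$. By (F1), half of this bound persists on a ball of fixed $\|\cdot\|$-radius. By (11), that ball contains $\mathcal N_{\delta''}$ when $\delta'$ and $\delta''$ are small.

For $t=0$, (9) confines $\mathcal N_\delta$ to an arbitrarily small ball around $0$. The claim then follows from (F1) and
$$\nabla^2\mathcal F(0)\preceq\big(2\sqrt{\xi''(0)}-1-\xi''(0)+o(1)\big)I.$$

Finally, let $\|y'-y\|\le\delta''/4$. Every point whose value is within $\delta''N/2$ of the maximum of $\mathcal F_{y'}$ belongs to $\mathcal N_{\delta''}$. Inside the ball, strong concavity gives quadratic decay from the maximizer $m_{y'}$. Outside it, the deficit is at least $\delta''N/2\ge\delta''|m-m_{y'}|^2/8$. Since $\|y\|\le C$ overwhelmingly, $y'$ is $A$-stable for a fixed $A$. ∎

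## 6. From macroscopic stability to covariance bounds

Assume (H1) throughout this section. Define the defect in the Poincaré inequality by
$$V_K(y)=\sup\big\{\operatorname{Var}_{\mu_y}f-K\mathcal E_y(f):\ \sup f-\inf f\le1\big\}\in[0,1].$$

**Lemma 9.** Fix $A,K\ge1$ and $\delta>0$. Whp, every $A$-stable $y$ satisfies
$$\|\operatorname{Cov}\mu_y\|_{\rm op}\le2A+3+\delta NV_K(y).$$

The argument below will close because $2A+3$ does not depend on $K$, and $\delta$ is arbitrary.

*Proof.* Stability and Lemma 7(c) give
$$F(y+u)-F(y)\le\langle u,m_y\rangle+A|u|^2/4+o(N)\qquad(\|u\|\le4).$$
The Gibbs variational principle with $u=2(\bar\nu-m_y)/A$ yields $|\bar\nu-m_y|^2\le A\,\mathrm{KL}(\nu\|\mu_y)+o(N)$ for every $\nu$. Applying this also to $\mu_y$, we get
$$|\bar\nu-\bar\mu_y|^2\le A\,\mathrm{KL}(\nu\|\mu_y)+o(N).\tag{12}$$

Fix $|v|=1$, and put $\ell(x)=\langle v,x-\bar\mu_y\rangle$, $u=\varepsilon\sqrt N\,v$ and $T=2K$. Let $P_t$ be the semigroup with field $y$. Let $\pi_t$ be the law at time $t$ of the dynamics with field $y+u$, started from $\mu_y$.

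Relative entropy to $\mu_{y+u}$ decreases along $\pi_t$. Rearranging this inequality gives
$$\mathrm{KL}(\pi_T\|\mu_y)\le\langle u,\bar\pi_T-\bar\mu_y\rangle.$$
With (12), it follows that
$$\pi_T(\ell)\le|\bar\pi_T-\bar\mu_y|\le A\varepsilon\sqrt N+o(\sqrt N).$$

On the other hand, Duhamel's formula gives
$$\pi_T(\ell)=\varepsilon\sqrt N\int_0^T\pi_{T-t}\big(\langle v,\nabla_SP_t\ell\rangle\big)\,dt.$$
By Lemma 3(a),(b), replacing $\pi_{T-t}$ by $\mu_y$ changes the integral by at most $C_T\varepsilon+o(1)$. After this replacement, the integral equals
$$\int_0^T\mu_y\big(\langle\nabla_S\ell,\nabla_SP_t\ell\rangle\big)dt=\operatorname{Var}\ell-\operatorname{Var}P_K\ell,$$
with variances taken under $\mu_y$. Choosing $\varepsilon$ small, we conclude that
$$\operatorname{Var}\ell\le A+1+\operatorname{Var}P_K\ell.\tag{13}$$

Let $g$ be $\ell$ truncated to $[-s\sqrt N,s\sqrt N]$, where $16s^2=\delta$. Apply (12) to $\mu_y$ conditioned on either tail of $\ell$. This shows that both tails have exponentially small mass, so $\mu_y((\ell-g)^2)=o(1)$.

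The semigroup does not increase oscillation. By the definition of $V_K$,
$$\frac d{dt}\operatorname{Var}P_tg\le-\frac2K\big(\operatorname{Var}P_tg-4s^2NV_K(y)\big).$$
Hence $\operatorname{Var}P_K\ell\le2e^{-2}\operatorname{Var}\ell+8s^2NV_K(y)+o(1)$. Insert this into (13) and use $2e^{-2}<1/2$. ∎

### Proof of Theorem 2(a)

**Large fields.** Let $\Lambda$ be a large constant and $\|y\|\ge\Lambda$. Consider the convex cap $\{(x,y)\ge\|y\|/2\}$. By (F1), its complement has $\mu_y$-mass at most $e^{-N}$. On the cap, the Bakry–Émery curvature is at least $\|y\|/2-C\ge2$. By (F4),
$$V_1(y)\le e^{-N},\qquad\operatorname{Ent}_{\mu_y}f^2\le\mathcal E_y(f)+(N+3)e^{-N}\quad\text{for }|f|\le1.\tag{14}$$
For the second bound, use $\operatorname{Ent}g\le\mu_y(g\log(g/\alpha)-g+\alpha)$ with $g=f^2$. Take $\alpha$ to be $e^{-N}$ plus the conditional mean of $g$ on the cap.

Choose $T_*$ with $\mathbb P(\|y_{T_*}\|<\Lambda+1)\le e^{-N}$. Take $A$ and $\varepsilon\le1$ from Proposition 8. Set $A_1=2A+3$ and $K=e^{A_1T_*}$.

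**The self-consistent inequality.** Let $\mathbb P_y$ be the law of $y_s=y+sX+B_s$ with $X\sim\mu_y$. By (F3), this is a time-homogeneous Markov process. For $\tau\le T_*$ put
$$w(y,\tau)=e^{-N}+\mathbb P_y(\|y_\tau\|<\Lambda)+\int_0^\tau\mathbb P_y(y_s\text{ is not }A\text{-stable})\,ds.$$
If $f$ has oscillation at most $1$, Lemma 9 gives
$$|\operatorname{Cov}_{\mu_{y_s}}(f,x)|^2\le A_1\operatorname{Var}_{\mu_{y_s}}f+\delta NV_K(y_s)+N\mathbf 1\{y_s\text{ is not }A\text{-stable}\}.$$
Integrate the variance identity in (F3). Use (14) and $\mathbb E_y\mathcal E_{y_\tau}(f)=\mathcal E_y(f)$, and take the supremum over $f$. This gives
$$V_K(y)\le KNw(y,\tau)+K\delta N\int_0^\tau\mathbb E_yV_K(y_s)\,ds.$$
Apply this inequality at $(y_t,\tau-t)$ and average, noting that $\mathbb E_yw(y_t,\tau-t)\le w(y,\tau)$. Gronwall's lemma, run backwards in $t$, yields
$$V_K(y)\le KNe^{K\delta NT_*}w(y,\tau).\tag{15}$$

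Define $\tilde w$ like $w$, with the enlarged events $\{\|y_\tau\|<\Lambda+1\}$ and $\{y_s$ is within $\|\cdot\|$-distance $\varepsilon$ of a field that is not $A$-stable$\}$. For $\|u\|\le\varepsilon$ we have $d\mu_{y+u}/d\mu_y\le e^{2\varepsilon N}$, so
$$w(y+u,\tau)\le e^{2\varepsilon N}\tilde w(y,\tau).$$
By Proposition 8, there is $a>0$ with $\mathbb E_0\tilde w(y_t,T_*-t)\le e^{-8aN}$ for all $t\le T_*$. Decreasing $\varepsilon$ only decreases $\tilde w$, so we may assume $\varepsilon\le a$. Choose $\delta=a/(KT_*)$.

By Markov's inequality, $\tilde w(y_t,T_*-t)\le e^{-4aN}$ outside an event of probability $e^{-4aN}$. Combining this with (15), Lemma 9 and Proposition 8, for each $t\le T_*$ we have, with $\mathbb P_0$-probability at least $1-e^{-cN}$,
$$V_K(y_t+u)\le KNe^{-aN},\qquad\|\operatorname{Cov}\mu_{y_t+u}\|_{\rm op}\le A_1+1\qquad\text{for all }\|u\|\le\varepsilon.\tag{16}$$
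At $t=0$ this event is deterministic. It gives the variance bound in Theorem 2(a).

**Entropy.** Let $A_2=\max\{A_1+1,4/\varepsilon\}$. On the event (16), for all $u$,
$$\log\mu_{y_t}\big(e^{\langle u,x-\bar\mu_{y_t}\rangle}\big)\le A_2|u|^2/2.$$
For $\|u\|\le\varepsilon$ this is Taylor's formula. For larger $u$ it follows from the trivial bound $2|u|\sqrt N$.

By duality, $|\bar\nu-\bar\mu_{y_t}|^2\le2A_2\mathrm{KL}(\nu\|\mu_{y_t})$ for all $\nu$. Take $\nu\propto f^2\mu_{y_t}$ with $|f|\le1$. The entropy identity in (F3) gives
$$\frac d{dt}\mathbb E\operatorname{Ent}_{\mu_{y_t}}f^2\ge-A_2\,\mathbb E\operatorname{Ent}_{\mu_{y_t}}f^2-2Ne^{-cN}.$$
Integrate up to $T_*$ and apply (14). ∎

## 7. Completion of the proofs

### Proof of Theorem 2(b)

Let $c$ be the constant in part (a), and put $R=e^{cN/4}$. Let $f\ge0$ with $\mu(f^2)=1$, and put $g=(f-R)_+$. Then $\mu(g\ne0)\le R^{-2}$, so Proposition 6 gives
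$$N\mu(g^2)\le C\mathcal E(f).\tag{17}$$

Suppose first that $f$ vanishes on a set of measure at least $1/2$. By part (a),
$$\mu((f\wedge R)^2)\le2\operatorname{Var}_\mu(f\wedge R)\le C\mathcal E(f)+o(1).$$
With (17), this gives $1\le C\mathcal E(f)$. Apply this to the positive and negative parts of a function minus its median. We obtain a Poincaré inequality with a constant independent of $N$.

Now drop the assumption that $f$ vanishes. By (F1) and the log-Sobolev inequality for $\lambda$, every $\nu$ satisfies $\mathrm{KL}(\nu\|\mu)\le CI(\nu\|\mu)+CN$. With (17), this gives $\operatorname{Ent}_\mu g^2\le C\mathcal E(f)$.

For $h=f\wedge2R$, part (a) gives $\operatorname{Ent}_\mu h^2\le C\mathcal E(f)+o(1)$. Pointwise,
$$f^2\log f^2\le h^2\log_+h^2+4g^2\log_+(4g^2).$$
Since $\mu(g^2),\mu(h^2)\le1$, it follows that $\operatorname{Ent}_\mu f^2\le C\mathcal E(f)+C$. Rothaus's lemma completes the proof. ∎

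### Proof of Theorem 1(a)

Put
$$\omega(q)=(1-q)\sqrt{\xi''(q)},\qquad\omega_0=\frac{E_0-\sqrt{E_0^2-E_\infty^2}}{E_\infty}<1.$$
The function $\omega$ is unimodal and vanishes at $0$ and $1$. Its maximum, attained at $q=(p-2)/p$, equals $\omega_0\beta/\beta_{\rm BBM}$.

The limiting maximum of $\mathcal F/N$ on the sphere $\|m\|^2=q$ is
$$u(q)=\beta E_0q^{p/2}+\tfrac12\big[\log(1-q)+\theta(q)\big].$$
Using $\omega_0+\omega_0^{-1}=2E_0/E_\infty$, we find
$$2u'(q)=p\beta E_0q^{p/2-1}-z(q)=-\frac{(\omega(q)-\omega_0)(\omega(q)-\omega_0^{-1})}{1-q}.\tag{18}$$

If $\beta<\beta_{\rm BBM}$, then $\max\omega<\omega_0<1$. So (H1) holds, and $u'\le-c$. By Euler's identity, uniformly in $m$ and with $q=\|m\|^2$,
$$(m,\nabla\mathcal F(m))=pH(m)/N-qz(q)\le2qu'(q)+o(1).$$
Thus (H2) holds. Theorem 2(b) gives the log-Sobolev inequality, and with it the gap.

The curvature is bounded below by $-C$, and the diameter of $S$ is $\pi\sqrt N$. The log-Harnack inequality [BGL] therefore gives $\mathrm{KL}(P_1(x,\cdot)\|\mu)\le CN$ for all $x$. Exponential decay of entropy finishes the proof. ∎

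### Proof of Theorem 1(b)

As in [BJ], we build a bottleneck around a deep critical point. We use three facts about critical points of $H_p$ on $S$.

1. The expected number above level $NE$ is $e^{N\Theta(E)+o(N)}$, where $\Theta$ is continuous and $\Theta(E_0)=0$ [ABC].
2. For every $E<E_0$, whp there are exponentially many above level $NE$ [S17].
3. Conditionally on a given point being critical at level $NE$, its spherical Hessian is a GOE matrix with limiting spectrum $[-pE_\infty,pE_\infty]$, shifted by $-pE$ [ABC].

Fix $c_0<p(E_0-E_\infty)/2$. For $E$ near $E_0$, the Hessian in fact 3 has an eigenvalue above $-c_0$ with probability at most $e^{-c'N}$. Its determinant satisfies $\mathbb E\det^2\le e^{o(N)}(\mathbb E|\det|)^2$. This follows from Gaussian concentration of $\operatorname{Tr}\log\max\{|\cdot|,c_0\}$, which bounds $\log|\det|$ and equals it with probability $1-o(1)$.

By the Kac–Rice formula and Cauchy–Schwarz, the expected number of critical points with such an eigenvalue and with $|E-E_0|\le\eta$ is at most $e^{N(\Theta(E_0-\eta)-c'/2+o(1))}$. This tends to zero for small $\eta$.

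So for every small $\eta$, whp there are distinct critical points $\sigma,\sigma'$ above level $N(E_0-\eta)$ whose Hessians are at most $-c_0I$. By (F1), there are $\delta_0,c>0$ independent of $\eta$ such that $(\sigma,\sigma')\le1-\delta_0$ and
$$H_p(x)/N\le E_0+o(1)-c\,(1-(x,\sigma))\qquad\text{for }x\in S\text{ with }(x,\sigma)\ge1-\delta_0.\tag{19}$$

Let $\beta>\beta_{\rm BBM}$, and let $q_*$ be the larger root of $\omega=\omega_0$. By (18), we can choose $(1-\delta_0/2)\sqrt{q_*}<a<a'<\sqrt{q_*}$ such that $q_*$ is the unique maximizer of $u$ on $[a^2,1)$. For small $\delta$, consider the convex sets
$$\mathcal K=\{a\le(m,\sigma)\le a'\},\qquad\mathcal K'=\{(m,\sigma)\ge a,\ (m,\sigma')\ge\sqrt{q_*}-\delta\}.$$

We claim that $\mathcal F\le N(u(q_*)-c_1)$ on both sets, with $c_1>0$ independent of $\eta$. Both sets force $\|m\|^2\ge a^2$, so only the case of $\|m\|^2$ close to $q_*$ needs an argument. On $\mathcal K$, apply (19) to $m/\|m\|$. On $\mathcal K'$ this case cannot occur: $m$ would be close to $\sqrt{q_*}\,\sigma'$, which would give $(m,\sigma)<a$.

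By Lemma 7(a), both $\mathcal K$ and $\mathcal K'$ have unnormalized Gibbs weight at most $e^{N(u(q_*)-c_1+o(1))}$.

Since $\omega<1$ on $[q_*,1]$, Lemma 7(b) applies at $q_*$. The $\delta$-bands at latitude $\sqrt{q_*}$ around $\sigma$ and $\sigma'$ each have weight at least $e^{N(u(q_*)-\beta\eta-o(1))}$. The first band lies in $\{(x,\sigma)\ge a'\}$. The second, with $\mathcal K'$ removed, lies in $\{(x,\sigma)\le a\}$.

For small $\eta$, both of these regions therefore have mass at least $e^{c_1N/2}\mu(\mathcal K)$. Let $f$ equal $0$ on one region and $1$ on the other, and be affine in $(x,\sigma)$ on $\mathcal K$. Then $\mathcal E(f)/\operatorname{Var}_\mu f\le Ce^{-c_1N/2}$. ∎
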